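\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{theoremA}{Theorem~A}
\newtheorem*{theoremB}{Theorem~B}
\newtheorem*{corC}{Corollary~C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Row}{{\rm row}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Outliers in the spectrum of Wigner matrices with arbitrary entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, to first order, the extreme eigenvalues of an $n\times n$ symmetric random matrix $W_n$ with i.i.d.\ entries whose law is arbitrary and may depend on $n$. For sparse matrices with bounded entries, Tikhomirov and Youssef, and Alt, Ducatez and Knowles, proved that the norm is asymptotically a function of the largest Euclidean norm of a row. We show that their formula fails for some subgaussian entries, and that one correction makes it valid for every law. After centering, $\|W_n\|=(1+o(1))(\theta_n+\sigma_n^2/\theta_n)$, where $\sigma_n$ is the typical norm of a row and $\theta_n$ is the least $\theta\geq\sigma_n$ for which all denominators below are positive and
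$$\max_{i\leq n}\sum_{j=1}^n\frac{w_{ij}^2}{1-\theta^{-2}\big(\|\Row_j(W_n)\|_2^2-w_{ij}^2-\sigma_n^2\big)_+}\leq\theta^2+\sigma_n^2 .$$
No assumption on moments, tails or sparsity is needed. In particular:
\begin{itemize}
\item Seginer's inequality holds with the optimal constant $2+o(1)$ for all symmetric laws;
\item a Gaussian matrix with $\alpha\log n$ non-zero entries per row on average has outliers if and only if $\alpha<(2-3\cdot2^{-2/3})^{-1}$.
\end{itemize}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $W_n=(w_{ij})$ be an $n\times n$ real symmetric matrix whose entries on and above the diagonal are independent copies of a random variable $w$. The law of $w$ may depend on $n$. We write $\lambda_1\geq\dots\geq\lambda_n$ for the eigenvalues and $\|\cdot\|$ for the spectral norm. Suppose that $\E w=0$, $n\E w^2=\sigma_n^2$, and that Lindeberg's condition holds:
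\begin{equation}\label{eq:lind}
n\E\big[w^2\one_{|w|>t\sigma_n}\big]=o(\sigma_n^2)\quad\mbox{for every }t>0 .
\end{equation}
Then the spectral distribution of $W_n/\sigma_n$ tends to the semi-circular law on $[-2,2]$ \cite{Pastur}. Eigenvalues which stay away from this interval are called outliers. They have so far been studied one family of laws at a time.

For a fixed law with a finite fourth moment there are no outliers \cite{FK,BY}. For heavy tails they are produced by the largest entries \cite{Sosh,ABP}; the borderline case is treated in \cite{Dia,Han}. In the sparse model $w=b_n\xi$, where $b_n$ is Bernoulli with parameter $p_n$ and is independent of a bounded variable $\xi$, the behavior changes at $np_n\asymp\log n$ \cite{BBK1,BBK2,LVY}. The transition was found by Tikhomirov and Youssef, and independently by Alt, Ducatez and Knowles.

\begin{theorem*}[\cite{TY}; see also \cite{ADK}]
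Let $w=b_n\xi$, where $\xi$ is bounded, $\E\xi=0$, $\E\xi^2=1$, and $\sigma_n^2:=np_n\to\infty$. Put
\begin{equation}\label{eq:TY}
\rho_n^{\rm row}:=\theta_n^{\rm row}+\frac{\sigma_n^2}{\theta_n^{\rm row}},\qquad
\theta_n^{\rm row}:=\sqrt{\max\big(\max_i\|\Row_i(W_n)\|_2^2-\sigma_n^2,\,\sigma_n^2\big)} .
\end{equation}
Then, for fixed $k$, the $k$-th largest absolute value of an eigenvalue of $W_n$ is $(1+o(1))\rho_n^{\rm row}$ in probability.
\end{theorem*}

It is remarked in \cite{ADK} that boundedness can be relaxed, without saying how far. Unbounded $\xi$ have been studied for constant $np_n$ with Gaussian and Weibull tails \cite{GN,GHN}, for $np_n\gg\log n$ with subgaussian tails \cite{AB}, and for special heavy tails when $np_n$ exceeds every power of $\log n$ \cite{Han}. We know of no result for Gaussian $\xi$ in the window $np_n\asymp\log n$. This leaves three questions.
{\it
\begin{enumerate}
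\item Is \eqref{eq:TY} correct for unbounded $\xi$?
\item If not, which feature of the matrix does it miss?
\item Is there one formula valid for every law of the entries?
\end{enumerate}}

We answer all three. Since no moments are assumed, we need a scale defined by a quantile:
$$L_n:=\min\big\{L\geq0:\ \Prob\{\|\Row_1(W_n)\|_2>L\}\leq n^{-1/2}\big\}.$$
Call $(W_n)$ {\it essentially centered} if $n\E[w\one_{|w|\leq L_n}]=o(L_n)$. Let $\sigma_n\geq0$ be any numbers with
$$\sigma_n^2=n\E\big[w^2\one_{|w|\leq L_n}\big]+o(L_n^2),\quad\mbox{and put}\quad\Lambda(\theta):=\theta+\sigma_n^2/\theta\quad(\theta\geq\sigma_n),$$
with $\Lambda(0):=0$. For a symmetric matrix $M$ let
$$\beta_{ij}(M):=\big(\|\Row_j(M)\|_2^2-M_{ij}^2-\sigma_n^2\big)_+ .$$
Say that $\theta>\sigma_n$ is {\it admissible} for $M$ if $\theta^2>\max_{i,j}\beta_{ij}(M)$ and
\begin{equation}\label{eq:adm}
\sum_j\frac{M_{ij}^2}{1-\beta_{ij}(M)/\theta^2}\leq\theta^2+\sigma_n^2\quad\mbox{for all }i .
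\end{equation}
The admissible numbers form a half-line, and we denote its infimum by $\theta(M)$. Let $M^{(S)}$ be $M$ with the rows and columns indexed by $S$ removed.

\begin{theoremA}
Let $(W_n)$ be essentially centered. Put $\theta_n:=\theta(W_n)$ and $\rho_n:=\Lambda(\theta_n)$. Then $\|W_n\|/\rho_n\to1$ in probability. More generally, for fixed $k$ put
$$\theta_{n,k}:=\min_{|S|<k}\theta\big(W_n^{(S)}\big),\qquad\rho_{n,k}:=\Lambda(\theta_{n,k}).$$
Then $\lambda_k(W_n)/\rho_{n,k}$ and $-\lambda_{n+1-k}(W_n)/\rho_{n,k}$ tend to one in probability. Here $0/0:=1$.
\end{theoremA}

Every sequence of symmetric laws is essentially centered. So is every centered sequence satisfying \eqref{eq:lind}, and one may then take $\sigma_n^2=n\E w^2$. Indeed, in that case $\|\Row_1(W_n)\|_2/\sigma_n\to1$ in probability, so $L_n\geq\sigma_n/2$ and
$$n\big|\E[w\one_{|w|\leq L_n}]\big|\leq L_n^{-1}\,n\E[w^2\one_{|w|>L_n}]=o(L_n).$$
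In particular, Theorem~A applies with $\sigma_n^2=np_n$ to $w=b_n\xi$, for {\it every} centered $\xi$ of unit variance, as soon as $np_n\to\infty$.

Setting $\beta_{ij}=0$ in \eqref{eq:adm} gives \eqref{eq:TY}, so $\rho_n\geq\rho_n^{\rm row}$. The two are asymptotically equal when all entries are $o(L_n)$, which recovers the theorem above (Remark~\ref{r:TY}). To see what \eqref{eq:TY} misses, suppose that $w_{12}=t$ is large, and that the other entries of each of the first two rows have squares summing to $\sigma_n^2+a$. Then \eqref{eq:TY} gives $\theta^2=t^2+a$, while \eqref{eq:adm} gives the larger solution of $\theta^2=t\theta+a$. Two moderately heavy rows can be more likely than one very heavy row, so this configuration may determine the norm. One could expect ever deeper neighborhoods of a row to matter as the law varies. Theorem~A says that two steps always suffice.

The map $\Lambda$ is the one of the BBP transition for deformed Wigner matrices \cite{Peche}. It was suggested in \cite{TY} that the excess mass of a row acts as such a deformation. In our proof the deformation is a weighted forest built from the large entries and the excess masses.

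Seginer \cite{Seg} showed that the norm of a centered i.i.d.\ matrix is comparable to the largest norm of its rows and columns. Theorem~A gives, for all essentially centered sequences,
\begin{equation}\label{eq:seg}
\|W_n\|\leq(2+o(1))\max_i\|\Row_i(W_n)\|_2\quad\mbox{in probability}
\end{equation}
(Remark~\ref{r:seg}). For bounded $\xi$ this is in \cite{BBK2,TY}. Dense Gaussian matrices show that $2$ is optimal.

Our second theorem has no hypothesis on the law. Let $\one$ be the vector of ones, and let $\lambda_{|2|}$ be the eigenvalue with the second largest absolute value.

\begin{theoremB}
For any sequence of laws there are numbers $c_n$ such that $W_n-c_n\one\one^\top$ is essentially centered. For any such $c_n$, let $\Lambda,\theta_n,\rho_n$ be computed from $W_n-c_n\one\one^\top$. Then, in probability,
$$\frac{\|W_n\|}{\Lambda\big(\max(\theta_n,n|c_n|)\big)}\to1\qquad\mbox{and}\qquad\frac{|\lambda_{|2|}(W_n)|}{\rho_n}\to1 .$$
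\end{theoremB}

If $w=b_n\xi$ with $\E\xi^2=1$, $np_n\to\infty$ and $p_n\to0$, one may take $c_n=p_n\E\xi$. The largest eigenvalue of a dense non-centered matrix and of the Erd\H os--R\'enyi graph goes back to \cite{FK,KS}.

For subgaussian $\xi$ in the critical window the answer is deterministic.

\begin{corC}
Let $w=b_n\xi$ with $\E\xi=0$, $\E\xi^2=1$. Assume that
$$np_n/\log n\to\alpha\in(0,\infty),\qquad -t^{-2}\log\Prob\{|\xi|>t\}\underset{t\to\infty}{\longrightarrow}\kappa\in(0,\infty].$$
For $a\geq0$ and $u>0$ put
\begin{align*}
J(a)&:=\sup_{s\geq0}\big\{s(1+a)+1-\E e^{s\xi^2}\big\},\\
I(u)&:=\min_{0\leq a,a'\leq u}\Big\{J(a)+J(a')+\kappa\,\frac{(u-a)(u-a')}{u}\Big\},
\end{align*}
with $I:=J$ if $\kappa=\infty$. Let $\theta:=\sqrt{\max(1,I^{-1}(1/\alpha))}$. Then, for fixed $k$, in probability,
$$\frac{\lambda_k(W_n)}{\sqrt{np_n}}\to\theta+\frac1\theta,\qquad\frac{\max_i\|\Row_i(W_n)\|_2^2}{np_n}\to1+J^{-1}(1/\alpha),$$
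and $-\lambda_{n+1-k}(W_n)/\sqrt{np_n}\to\theta+1/\theta$. In particular:
\begin{itemize}
\item (Gaussian entries) If $\xi$ is Gaussian then $I=J$, and there are outliers if and only if $\alpha<(2-3\cdot2^{-2/3})^{-1}\approx9.08$. For this $\xi$, $\lambda_k(W_n)/\rho_n^{\rm row}\to1$ whenever $np_n\to\infty$.
\item (Failure of the row formula) If $\kappa<\infty$ and $\E e^{\kappa\xi^2}<\infty$, then for all small $\alpha$ the limit of $\|W_n\|/\rho_n^{\rm row}$ is greater than one.
\item (Outliers without heavy rows) If $2\kappa\big(\E\xi^4e^{\kappa\xi^2}\big)^2<1$, then $I(1)<J(1)$. For $1/J(1)<\alpha<1/I(1)$ there are outliers, although with probability tending to one every row has squared norm below $2np_n$.
\end{itemize}
\end{corC}

The last two items apply to the density proportional to $e^{-cx^2}(1+x^2)^{-3}$ with small $c>0$, rescaled to unit variance. The function $J$, and its value in the Gaussian case, appear in the large deviation results of \cite{AB} for $np_n\gg\log n$.

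All our statements are of first order and concern a fixed $k$. For bounded entries \cite{ADK} also gives rates and a growing number of eigenvalues, and \cite{ADK2} finds the fluctuations for Erd\H os--R\'enyi graphs. We do not improve on those results.

\section{Overview of the proof}

{\bf The scale.} Normalize so that $L_n=1$. This alone forces the entries below $1$ to have subgaussian tails on the scale $1/\sqrt{\log n}$. Hence the entries above a fixed $\eps$ form a forest $Y$ with components of bounded size. Separating the large weights in this way is standard; see \cite{GN,GHN,Han}. To each vertex $x$ of $Y$ we attach a pendant edge of weight $\sqrt{a_x}$, where $a_x$ is the excess mass of the small entries in row $x$. The norm of the resulting forest turns out to be the BBP parameter $\theta$.

\medskip
{\bf Small entries.} The Ihara--Bass formula and a bound on non-backtracking walks give $X\preceq\theta+\theta^{-1}\diag(\|\Row_x(X)\|_2^2)+o(1)$ for a matrix $X$ with small entries \cite{BBK2,ADK}. In \cite{ADK} this is followed by a study of eigenvectors near heavy rows. We instead show that the term $\theta$ can be deleted on any rare set of vertices, by giving those vertices a large weight in the non-backtracking matrix. The weights must be independent of $X$, so we detect the heavy rows from a small random sample of their entries.

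\medskip
{\bf Why two steps suffice.} Moving all edges of a tree to one vertex does not decrease its norm, and barely changes its probability. The resulting star could still be too rare to occur. We make it frequent by lowering an excess slightly or, if the diameter is at least four, by deleting the lightest edge. Only trees of diameter at most three remain, and \eqref{eq:adm} sees them.

\medskip
{\bf Lower bound.} We locate $k$ disjoint copies of an almost optimal tree and extend its top eigenvector by a polynomial in an independent minor.

\section{Preliminaries}

We write w.h.p.\ for ``with probability tending to one''. For random quantities, $o(1)$ refers to convergence in probability. Parameters other than $n$ are fixed unless stated otherwise, and $n$ is large. We drop the index $n$ from $W_n$ and $\sigma_n$. The submatrix of $M$ with rows in $A$ and columns in $B$ is $M_{AB}$. The function $\Lambda$ is increasing and $1$-Lipschitz on $[\sigma,\infty)$.

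In Sections 3--7 we assume that
\begin{equation}\label{eq:H}
\begin{gathered}
\Prob\{\|\Row_1(W)\|_2>1\}\leq n^{-1/2},\\
n\E[w\one_{|w|\leq1}]\to0,\qquad\sigma^2=n\E[w^2\one_{|w|\leq1}]+o(1).
\end{gathered}
\end{equation}
For $t\in(0,1]$ let $\mu_t:=\E[w\mid|w|\leq t]$. Define symmetric matrices $X^t,Y^t$ with zero diagonal, and numbers $D_x^t$, by
$$X^t_{xy}:=(w_{xy}-\mu_t)\one_{|w_{xy}|\leq t},\quad Y^t_{xy}:=w_{xy}\one_{|w_{xy}|>t},\quad D^t_x:=\sum_{y=1}^nw_{xy}^2\one_{|w_{xy}|\leq t}.$$
We identify a symmetric matrix with zero diagonal with a weighted graph.

\subsection{Tail estimates}
The first lemma uses only the first line of \eqref{eq:H}.

\begin{lemma}\label{l:tails}
Let $s:=\frac18\log n$ and $t\in(0,1]$.
\begin{itemize}
\item[(a)] We have $n\E[(e^{sw^2}-1)\one_{|w|\leq1}]\leq4s$ and $n\Prob\{|w|>t\}\leq n^{-t^2/9}$. Also $\Prob\{D_1^1>6\}\leq n^{-3/2}$.
\item[(b)] Let $u_1,\dots,u_l$, $l\leq n$, be independent copies of a variable $u$ with $0\leq u\leq w^2\one_{|w|\leq1}$. Then, for $0\leq z\leq8$,
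$$\Prob\Big\{\Big|\sum\nolimits_i(u_i-\E u)\Big|\geq z\Big\}\leq2n^{-z^2/128}.$$
\item[(c)] W.h.p., $\max_x|w_{xx}|\leq t$, $\max_xD_x^1\leq6$, and $Y^t$ is a forest with at most $n^{1-t^2/10}$ non-isolated vertices, whose components have at most $r(t):=\lceil10/t^2\rceil$ vertices.
\end{itemize}
\end{lemma}
\begin{proof}
(a) From $\Prob\{|w|\leq1\}^n\geq1-n^{-1/2}$ we get $n\Prob\{|w|>1\}\leq2n^{-1/2}$. Let $D:=D_1^1$, so that $\Prob\{D>1\}\leq n^{-1/2}$. When the partial sums of $D$ first exceed $1$, they are at most $2$. Hence $\Prob\{D>z+2\}\leq n^{-1/2}\Prob\{D>z\}$ for $z\geq0$, and $\Prob\{D>2l\}\leq n^{-l/2}$. It follows that
$$\E e^{sD}\leq\sum_{l\geq0}n^{(l+1)/4-l/2}\leq e^{3s}.$$
Taking $n$-th roots gives the first bound. Markov's inequality then gives the second.

(b) For $v\geq0$ and $\tau\in[0,1]$ we have $e^{\pm\tau v}-1\mp\tau v\leq\tau^2(e^v-1)$. By (a), the logarithm of $\E\exp(\pm\tau s\sum_i(u_i-\E u))$ is at most $4\tau^2s$. Take $\tau=z/8$.

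(c) By (a), the expected number of cycles in $Y^t$ is at most $\sum_{l\geq3}n^{-lt^2/9}$. The expected number of subtrees with $r(t)$ edges is $O(n^{1-r(t)t^2/9})$, and that of non-isolated vertices is at most $n^{1-t^2/9}$. The other two claims are union bounds.
\end{proof}

By (a), $n\E[w^2\one_{|w|\leq1}]\leq4$, so $\sigma^2\leq4+o(1)$. Since the bound on $\Prob\{|w|>t\}$ holds for every fixed $t$, it also gives
\begin{equation}\label{eq:mom}
n\E[w^2\mid|w|\leq t]=\sigma^2+o(1),\qquad n\E[w^l\mid|w|\leq t]\to0\quad(l=1\mbox{ or }l\geq3).
\end{equation}
In particular $\E D_x^t=\sigma^2+o(1)$ and $n\mu_t\to0$. Together with (c), this shows that
\begin{equation}\label{eq:split}
\|W-X^t-Y^t\|=o(1),\qquad\max_x\big(\|\Row_x(X^t)\|_2^2-D_x^t\big)\leq o(1).
\end{equation}
Given $Y^t$, the entries of $X^t$ above the diagonal are independent, centered, bounded by $2t$, and of variance at most $(\sigma^2+o(1))/n$.

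\begin{lemma}\label{l:rare}
Let $\gamma\in(0,1)$, and let $u_y\in[0,t^2]$ be at most $n^{1-\gamma}$ independent variables with $\E u_y\leq5/n$. Then $\Prob\{\sum_yu_y>3t^2/\gamma\}\leq e^{5/t^2}n^{-3}$.
\end{lemma}
\begin{proof}
By convexity, $\E n^{\gamma u_y/t^2}\leq1+5n^{\gamma-1}/t^2$. Multiply these bounds and use Markov's inequality.
\end{proof}

Let $\nu_\sigma$ be the semi-circular law on $[-2\sigma,2\sigma]$, with $\nu_0=\delta_0$. Recall that $\int(\Lambda(\theta)-z)^{-1}d\nu_\sigma(z)=1/\theta$ for $\theta>\sigma$. We need a weak form of the isotropic semi-circular law.

\begin{lemma}\label{l:iso}
Let $A$ be a symmetric matrix of size $n-o(n)$ whose entries on and above the diagonal are independent, with the law of $w$ given $|w|\leq t$. Let $v,v'$ be deterministic vectors of bounded norm. Then, for each $l\geq0$,
$$\ip{v}{A^lv'}=\ip{v}{v'}\int z^l\,d\nu_\sigma(z)+o(1).$$
\end{lemma}
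\begin{proof}
Expand $\ip{v}{A^lv'}$ over walks and group them by shape. Let the graph of a shape have $\mathsf v$ vertices and $\mathsf e\geq\mathsf v-1$ edges, loops included. By \eqref{eq:mom}, each edge contributes $O(1/n)$ to the expectation, and $o(1/n)$ unless it is traversed exactly twice. In the sum over labelings, a vertex contributes $O(n)$, $O(\sqrt n)$ or $O(1)$ according to whether it carries none, one or more of the factors $v_i,v_i'$. So this sum is $O(n^{\mathsf v-1})$. Only trees with every edge traversed twice survive. These walks are closed, are counted by Catalan numbers, and give the stated mean.

The variance is a sum over pairs of walks with a common edge. Their union is connected and carries four factors. The sum over labelings is $O(n^{\mathsf v-1})$, and it is $O(n^{\mathsf v-3/2})$ unless all four endpoints coincide. So a shape is negligible unless it consists of two closed walks on a tree. In that case the common edge is traversed at least four times, and the shape is again negligible.
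\end{proof}

\subsection{Forests with a potential}
Let $F$ be a weighted forest and let $a\geq0$ be a function on its vertices, called a potential. Attach to each vertex $x$ a new pendant edge of weight $\sqrt{a_x}$, and let $\|F\|_a$ be the norm of the resulting forest. The signs of the weights of a forest can be changed by conjugating with a diagonal matrix of signs. Hence its spectrum is symmetric, and its norm is monotone in the absolute values of the weights. The pendant edges form a matching, so
\begin{equation}\label{eq:F1}
\|F\|_a\leq\|F\|_{(a-z)_+}+\sqrt z\qquad(z\geq0).
\end{equation}
Taking the Schur complement of the new vertices gives, for $\theta>0$,
\begin{equation}\label{eq:F2}
\|F\|_a\leq\theta\quad\Longleftrightarrow\quad F+\theta^{-1}\diag(a)\preceq\theta,
\end{equation}
and likewise with strict inequalities. For the same reason, a pendant edge at $x$ whose leaf has zero potential may be removed if its squared weight is added to $a_x$.

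Suppose that $F$ is a tree of depth at most two with root $x$, and that $a=0$ at depth two. For a child $y$ of $x$ let $\beta_y:=a_y+\sum_{z\neq x}F_{yz}^2$. One more Schur complement gives, for $\theta^2>\max_y\beta_y$,
\begin{equation}\label{eq:F3}
\|F\|_a\leq\theta\quad\Longleftrightarrow\quad a_x+\sum_y\frac{F_{xy}^2}{1-\beta_y/\theta^2}\leq\theta^2 .
\end{equation}

\section{Reduction to stars}

Fix $k\geq1$ and $\zeta\in(0,1/100]$. Let $\delta:=\zeta^4/20$, let $\eps>0$ be sufficiently small in terms of $k$ and $\zeta$, and let $\eta:=\eps^2\delta^2/5000$. In particular we assume $k\eps^2\leq\delta/8$. Write
$$Y:=Y^\eps,\qquad D_x:=D_x^\eps,\qquad a_x:=(D_x-\sigma^2)_+,\qquad r:=r(\eps),$$
$$\pi(t):=n\Prob\{|w|\geq t\},\qquad\psi(z):=\Prob\{D_1\geq\sigma^2+z\}.$$
By Lemma~\ref{l:tails}, $\pi(t)\leq n^{-\eps^2/9}$ for $t>\eps$, and $\psi(-\delta)\geq1/2$.

A {\it pattern} is a star with center $0$, leaves $1,\dots,l$ ($l\geq0$), edge weights $t_i>\eps$, and a potential $a_0',\dots,a_l'$. Call it {\it frequent} if
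$$\prod_{i=1}^l\pi(t_i)\prod_{i=0}^l\psi(a_i'-2\delta)\geq n^{-1+\eta}.$$
A frequent pattern has $l\leq r$ and $\sigma^2+a_i'\leq7$. Let $\vartheta=\vartheta_n<\infty$ be the supremum of the norms $\|\cdot\|_{a'}$ of frequent patterns; it is deterministic. Let $\tau_k$ be the $k$-th largest norm of a component of $Y$, and put
$$\Theta:=\max(\sigma,\vartheta,\tau_k).$$
We will show that both $\lambda_k(W)$ and $\rho_{n,k}$ are close to $\Lambda(\Theta)$. Below, a single vertex counts as a subtree.

\begin{lemma}\label{l:first}
W.h.p., every subtree $T$ of $Y$ satisfies
$$\prod_{e\in E(T)}\pi(|w_e|)\prod_{x\in T}\psi(a_x-\delta)\geq n^{-1-\eta}.$$
\end{lemma}
\begin{proof}
Fix a tree $T$ on $m\leq r$ vertices of $[n]$. For $x\in T$ put $D_x':=\sum_{y\notin T}w_{xy}^2\one_{|w_{xy}|\leq\eps}$. The variables $\pi_e:=\pi(|w_e|)$ and $\psi_x:=\psi(D_x'-\sigma^2)$ are independent, and
$$\Prob\{\pi_e\leq z\}\leq z/n,\qquad\Prob\{\psi_x\leq z\}\leq z .$$
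Hence, with $\iota:=\eta/4$, we have $\E[\pi_e^{\iota-1}\one_{\pi_e\leq1}]\leq1/(n\iota)$ and $\E\psi_x^{\iota-1}\leq1/\iota$. By Markov's inequality, the probability that $T\subset Y$ and $\prod\pi_e\prod\psi_x\leq n^{-1-\eta/2}$ is
$$O\big(n^{-(m-1)}n^{-(1+\eta/2)(1-\iota)}\big)=o(n^{-m}).$$
So w.h.p.\ this happens for no $T$.

Apply Lemma~\ref{l:tails}(c) with $t:=\min(\eps,\sqrt{\delta/r})$. Since $Y^t$ is a forest, for any subtree $T$ of $Y$ the entries of $W_{TT}$ off the edges of $T$ are at most $t$ in absolute value. Thus $D_x\leq D_x'+\delta$. If $a_x>0$ this gives $\psi(a_x-\delta)\geq\psi_x$. If $a_x=0$ then $\psi(a_x-\delta)\geq1/2\geq\psi_x/2$. The lemma follows.
\end{proof}

\begin{lemma}\label{l:gain}
For all $z\geq\delta$ we have $\psi(z)\leq4n^{-\delta^2/2048}\,\psi(z-\delta)$.
\end{lemma}
\begin{proof}
Let $S_1,\dots,S_n$ be the centered partial sums of $D_1$, and let $\mathcal E$ be the event that one of them reaches $z-\delta/2$. At the first such time the sum is at most $z-\delta/2+\eps^2$. If $D_1\geq\sigma^2+z$, then $\mathcal E$ occurs and the remaining increment is at least $\delta/4$. By Lemma~\ref{l:tails}(b), $\psi(z)\leq2n^{-\delta^2/2048}\Prob(\mathcal E)$. On the other hand, if $\mathcal E$ occurs and the remaining increment is at least $-\delta/4$, then $D_1\geq\sigma^2+z-\delta$. Hence $\psi(z-\delta)\geq\Prob(\mathcal E)/2$.
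\end{proof}

\begin{prop}\label{p:stars}
W.h.p.\ the following hold.
\begin{itemize}
\item[(i)] Every subtree $T$ of $Y$ with $\|T\|>\vartheta$ is a whole component of $Y$ and has diameter at most three.
\item[(ii)] There is a set $S$ with $|S|<k$ and $\|Y^{(S)}\|_a\leq\Theta+\zeta$.
\end{itemize}
\end{prop}
\begin{proof}
Assume the conclusion of Lemma~\ref{l:first}. Take any subtree and delete one edge $e$. Since $\pi(|w_e|)\leq n^{-\eps^2/9}$, the star formed by the remaining weights, with zero potential, is frequent. Its squared norm is the sum of its squared weights.

(i) The spectrum of a tree $T$ is symmetric, so $\sum_{e\in E(T)}w_e^2$ is the sum of the squares of its positive eigenvalues. If $T$ is not a whole component, it is obtained from a larger subtree by deleting an edge. Then $\|T\|^2\leq\sum_ew_e^2\leq\vartheta^2$. If $T$ has diameter at least four, it contains two disjoint edges not joined by an edge. By interlacing, $\lambda_2(T)\geq\min_e|w_e|$. Therefore
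$$\|T\|^2\leq\sum\nolimits_ew_e^2-\min\nolimits_ew_e^2\leq\vartheta^2 .$$

(ii) We first show that every subtree $T$ satisfies
\begin{equation}\label{eq:dich}
\|T\|_a\leq\max\big(\vartheta,\|T\|+\sqrt{2\delta}\big).
\end{equation}
If $a\leq2\delta$ on $T$, this follows from \eqref{eq:F1}. Otherwise let $\theta:=\|T\|_a$. We may take the weights to be positive. By \eqref{eq:F2} there is a unit vector $f\geq0$ with $\ip{f}{(T+\theta^{-1}\diag(a))f}=\theta$. Root $T$ at a vertex where $f$ is largest. Replace the edge from each other vertex to its parent by an edge of the same weight to the root. The quadratic form does not decrease, so the resulting pattern, with potential $a$, has norm at least $\theta$. Some $a_x$ exceeds $2\delta$, and Lemma~\ref{l:gain} with $z=a_x-\delta$ shows that the pattern is frequent. This proves \eqref{eq:dich}.

Let $S$ contain one vertex from each of the $k-1$ components of $Y$ of largest norm. A component of $Y^{(S)}$ is either one of the other components of $Y$, or a proper subtree of a component. By (i), its norm is at most $\max(\tau_k,\vartheta)$. Now apply \eqref{eq:dich}.
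\end{proof}

\section{Contribution of the small entries}

The next lemma is a vertex-weighted version of the inequality in \cite{BBK2,ADK}. Its right side has the form of Lehner's formula \cite{Lehner}. We count walks as in \cite{BBK2}. The results of that paper do not apply directly, because they would require a bound on the largest weight in place of the mean square.

\begin{lemma}\label{l:IB}
Let $K\geq1$, $0<c\leq1/2$ and $h\leq c/(100K)$. Let $X$ be an $n\times n$ symmetric matrix with zero diagonal and independent centered entries above it, with $|X_{xy}|\leq h$ and $\E X_{xy}^2\leq1/n$. Let $g_x\in(0,K]$ be deterministic, with $\sum_xg_x^2\leq(1-c)n$. Then, for $n\geq n_0(K,c)$, with probability at least $1-1/n$,
$$X\preceq\diag\Big(\frac1{g_x}+(1+2Kh)\sum\nolimits_yX_{xy}^2\,g_y\Big).$$
\end{lemma}
\begin{proof}
Put $H_{xy}:=\sqrt{g_xg_y}\,X_{xy}$, and let $B$ be the non-backtracking matrix,
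$$B_{(x,y),(x',y')}:=H_{x'y'}\one_{y=x'}\one_{x\neq y'} .$$
For $z\geq1$ define
$$H(z)_{xy}:=\frac{zH_{xy}}{z^2-H_{xy}^2},\qquad M(z):=\diag\Big(1+\sum_y\frac{H_{xy}^2}{z^2-H_{xy}^2}\Big).$$
The Ihara--Bass formula \cite[Lemma~4.1]{BBK2} states that $z$ is an eigenvalue of $B$ if and only if $M(z)-H(z)$ is singular. This matrix tends to the identity as $z\to\infty$. So if the spectral radius of $B$ is less than one, then $H(1)\preceq M(1)$. A symmetric matrix is dominated by the diagonal matrix of its absolute row sums. Applying this to $H-H(1)$, we get
$$H\preceq\diag\Big(1+\sum\nolimits_y\frac{H_{xy}^2}{1-|H_{xy}|}\Big).$$
Conjugation by $\diag(g_x^{-1/2})$ gives the claim. It therefore suffices to show that $\E\|B^\ell\|_{HS}^2\leq1/n$ for $\ell:=\lceil4c^{-1}\log n\rceil$.

We have $\E\|B^\ell\|_{HS}^2\leq n\sum|\E H(\mathcal P)H(\mathcal P')|$. Here $\mathcal P,\mathcal P'$ range over non-backtracking walks of length $\ell$ with the same start and the same end, and $H(\mathcal P)$ is the product of the entries along $\mathcal P$. Follow $\mathcal P$ and then $\mathcal P'$ backwards. This is a closed walk of length $2\ell$, which can backtrack only at the start and the end. Let its graph have $\mathsf v$ vertices and $\mathsf e$ edges. We may assume that every edge $e$ has multiplicity $m_e\geq2$. Put
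$$\chi:=\mathsf e-\mathsf v+1\geq0,\qquad j:=2\ell-2\mathsf e=\sum\nolimits_e(m_e-2).$$
A vertex $x$ is visited $m_x=\frac12\sum_{e\ni x}m_e$ times, and $m_x\geq2$ except possibly at the start and the end.

The expectation is at most $n^{-\mathsf e}h^j\prod_xg_x^{m_x}$ in absolute value. We have $\sum_xg_x\leq n$, and $\sum_xg_x^m\leq(1-c)nK^{m-2}$ for $m\geq2$. Also $2\ell-2\mathsf v+2=j+2\chi$. So the sum over all labelings of a given shape is at most
\begin{equation}\label{eq:shape}
n^{1-\chi}(1-c)^{\mathsf v-2}K^{j+2\chi}h^j\leq2n(1-c)^\ell(2K^2/n)^\chi(2Kh)^j .
\end{equation}

To count shapes, call a vertex special if it is the start, the end, or has degree at least three. All other vertices have degree two, and $\sum_x(\deg x-2)=2\chi-2$. Hence there are at most $2\chi+2$ special vertices, their degrees sum to at most $6\chi+2$, and each degree is at most $2\chi+2$. The graph is a subdivision of a multigraph on the special vertices with at most $3\chi+1$ edges. Since $\chi\leq\ell$, there are at most $\ell^{C(\chi+1)}$ such graphs with the start and end marked, where $C$ is universal.

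Given the graph, the walk is determined by its steps out of special vertices. There are at most $6\chi+2+j$ such steps, with at most $2\chi+2$ choices each. After increasing $C$, the number of shapes is at most $\ell^{C(\chi+1)}(2\chi+2)^j$. Finally,
$$\sum_{j\leq2\ell}\big(4Kh(\chi+1)\big)^j\leq e^{8Kh\ell(\chi+1)}\leq n^{(\chi+1)/3}.$$
Together with \eqref{eq:shape} and $(1-c)^\ell\leq n^{-4}$, this gives
$$\E\|B^\ell\|_{HS}^2\leq2\ell^Cn^{-5/3}\sum_{\chi\geq0}\big(2K^2\ell^Cn^{-2/3}\big)^\chi\leq1/n.\qedhere$$
\end{proof}

\begin{prop}\label{p:small}
For each $\gamma\in(0,1)$ there is $t_0=t_0(\zeta,\gamma)>0$ such that the following holds for $t\leq t_0$. Let $U\subset[n]$ be determined by $Y^t$, with $|U|\leq n^{1-\gamma}$ w.h.p. Let $\theta\in[\sigma+\zeta,2/\zeta]$ be deterministic, and put $V:=U\cup\{x:D_x^t>\sigma^2+\zeta^2\}$. Then w.h.p.
$$X^t\preceq\diag\big(\theta\one_{x\notin V}+D_x^t/\theta+\zeta\big).$$
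\end{prop}
\begin{proof}
Let $\omega_{xy}=\omega_{yx}$ be independent Bernoulli variables with parameter $q:=\zeta^3$, independent of $W$. Put $X'_{xy}:=(1-\omega_{xy})X^t_{xy}$ and
$$V_\omega:=U\cup\Big\{x:\ \sum\nolimits_y\omega_{xy}w_{xy}^2\one_{|w_{xy}|\leq t}>q(\sigma^2+\zeta^2/2)\Big\}.$$
By Lemma~\ref{l:tails}(b) and Markov's inequality, $|V_\omega|\leq n^{1-\gamma'}$ w.h.p., where $\gamma'>0$ depends only on $\zeta$ and $\gamma$.

Condition on $\omega$, on $Y^t$, and on the entries $w_{xy}$ with $\omega_{xy}=1$. Then $V_\omega$ is fixed, and $X'$ has independent centered entries. Let $g_x:=4/\zeta$ on $V_\omega$ and $g_x:=1/\theta$ elsewhere, and let $\varsigma:=\sigma+\zeta/2$. Since $\varsigma/\theta\leq1-\zeta/6$, Lemma~\ref{l:IB} applies to $X'/\varsigma$ and $\varsigma g$, with $K=12/\zeta$, $c=\zeta/6$ and $h=4t/\zeta$. It gives, w.h.p.,
$$X'\preceq\diag\Big(1/g_x+(1+96t/\zeta^2)\sum\nolimits_y(X'_{xy})^2g_y\Big).$$
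By Lemma~\ref{l:rare}, w.h.p.\ $\sum_{y\in V_\omega}(X'_{xy})^2\leq12t^2/\gamma'$ for all $x$. Using \eqref{eq:split} and $D_x^t\leq6$, we conclude that for small $t_0$, w.h.p.,
\begin{equation}\label{eq:omega}
X'\preceq\diag\big(\theta\one_{x\notin V_\omega}+D_x^t/\theta+\zeta/3\big).
\end{equation}

By Fubini's theorem, w.h.p.\ the matrix $W$ is such that $\max_xD_x^t\leq6$ and \eqref{eq:omega} holds with probability at least $3/4$ over $\omega$. Fix such a $W$ and any unit vector $f$. From now on only $\omega$ is random.

The variable $\ip{f}{X'f}$ has mean $(1-q)\ip{f}{X^tf}$ and variance at most $8qt^2\leq t^2$. So with probability at least $3/4$ it is no more than $2t$ below its mean. For $x\in V\setminus U$, the sum in the definition of $V_\omega$ has mean $qD_x^t>q(\sigma^2+\zeta^2)$ and variance at most $6qt^2$. Hence $\Prob\{x\notin V_\omega\}\leq24t^2\zeta^{-7}$. So with probability at least $3/4$,
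$$\sum\nolimits_{x\in V\setminus V_\omega}f_x^2\leq96t^2\zeta^{-7}.$$
Some $\omega$ satisfies these two bounds and \eqref{eq:omega}. For small $t_0$ we obtain
$$(1-q)\ip{f}{X^tf}\leq\sum\nolimits_xf_x^2\big(\theta\one_{x\notin V}+D_x^t/\theta\big)+\zeta/2 .$$
The right side is at most $9/\zeta$, so dividing by $1-q$ increases it by at most $\zeta/2$.
\end{proof}

\section{Upper bound for largest eigenvalues}

For $S\subset[n]$ put $\Theta_S:=\max(\sigma,\|Y^{(S)}\|_a)$. The potential $a$ is still computed from the full matrix.

\begin{prop}\label{p:upper}
W.h.p., for all $S$ with $|S|<k$,
$$\lambda_1(W^{(S)})\leq\Lambda(\Theta_S)+8\zeta(1+\Theta_S).$$
\end{prop}
\begin{proof}
Lemma~\ref{l:IB}, applied to $X^\eps/3$ with $g\equiv3/4$, gives $X^\eps\preceq7$ w.h.p. So $\lambda_1(W^{(S)})\leq\Theta_S+8$, which suffices if $\Theta_S>1/\zeta$. Otherwise choose $\theta$ in the finite set
$$\mathcal G:=\{\sigma+\zeta,\sigma+2\zeta,\dots\}\cap[0,2/\zeta]$$
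with $\Theta_S\leq\theta\leq\Theta_S+\zeta$.

Proposition~\ref{p:small} requires a gap between the small entries and the large ones. We find one by the pigeonhole principle. Let $R:=\lceil24/\zeta^2\rceil$ and $t_1:=\zeta/\sqrt k$, and let
$$t_{j+1}:=\min\big(t_j/2,\ t_0(\zeta,t_j^2/10)\big),\qquad j\leq R.$$
We take $\eps\leq t_{R+1}$. Let $U_j$ be the set of non-isolated vertices of $Y^{t_j}$. By Lemma~\ref{l:tails}(c), w.h.p.\ the conclusion of Proposition~\ref{p:small} holds with $t=t_{j+1}$ and $U=U_j$, for all $j\leq R$ and all $\theta\in\mathcal G$.

Let $f$ be a unit vector vanishing on $S$, and put $Z_j:=Y^{t_{j+1}}-Y^{t_j}$. Since $\sum_j\|\Row_x(Z_j)\|_2^2\leq6$ for every $x$, some $j$ satisfies
$$\sum\nolimits_xf_x^2\|\Row_x(Z_j)\|_2^2\leq6/R .$$
Root the components of the forest $Z_j$, and let $p(y)$ be the parent of $y$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:band}
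\ip{f}{Z_jf}=2\sum\nolimits_y(Z_j)_{p(y)y}f_{p(y)}f_y\leq2\sqrt{6/R}\leq\zeta .
\end{equation}

Write $t:=t_{j+1}$. Let $T$ be a component of $(Y^{t_j})^{(S)}$. Consider the entries $w_{xy}$ with $x\in T$, $y\notin S$ and $\eps<|w_{xy}|\leq t$. Since $Y$ is a forest, they join $T$ to distinct vertices outside $T$. Let $a_x'$ be $a_x$ plus the sum of the squares of these entries in row $x$. Treating them as pendant edges gives $\|T\|_{a'}\leq\Theta_S\leq\theta$. Moreover, $D_x^t\leq\sigma^2+a_x'+kt_1^2=\sigma^2+a_x'+\zeta^2$. By \eqref{eq:F2}, on vectors vanishing on $S$,
$$Y^{t_j}+\theta^{-1}\diag(D^t)\preceq\theta+(\sigma^2+\zeta^2)/\theta\leq\Lambda(\theta)+\zeta .$$
Let $V\supset U_j$ be the set from Proposition~\ref{p:small}. The matrix $Y^{t_j}$ is supported on $V\times V$, and we apply the last inequality to the restriction of $f$ to $V$. For $x\notin V$ we have $\theta+D_x^t/\theta\leq\Lambda(\theta)+\zeta$. Hence
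$$\ip{f}{(X^t+Y^{t_j})f}\leq\Lambda(\theta)+2\zeta .$$
By \eqref{eq:split} and \eqref{eq:band}, $\ip{f}{Wf}\leq\Lambda(\theta)+4\zeta\leq\Lambda(\Theta_S)+5\zeta$.
\end{proof}

\begin{prop}\label{p:upper2}
W.h.p., $\theta(W^{(S)})\leq\Theta_S+\zeta$ for all $S$.
\end{prop}
\begin{proof}
Let $U_x$ be the set of $y\neq x$ with $\sum_{z\neq x}w_{yz}^2>\sigma^2+\delta$. It is independent of row $x$. By Lemma~\ref{l:tails}, w.h.p.\ at most $n^{1-\gamma}$ rows have squared norm above $\sigma^2+\delta$, where $\gamma:=\delta^2/600$. So, by Lemma~\ref{l:rare}, w.h.p.
\begin{equation}\label{eq:Ux}
\sum\nolimits_{y\in U_x\cup\{x\}}w_{xy}^2\one_{|w_{xy}|\leq\eps}\leq4\eps^2/\gamma\leq\zeta^2/2\quad\mbox{for all }x .
\end{equation}
Let $\theta:=\Theta_S+\zeta$ and $\beta_{xy}:=\beta_{xy}(W^{(S)})$. In what follows, all indices lie outside $S$. We have
$$\beta_{xy}\leq a_y+\sum\nolimits_{z\neq x}Y_{yz}^2\leq\Theta_S^2 ,$$
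so $\phi_{xy}:=(1-\beta_{xy}/\theta^2)^{-1}\leq\theta/\zeta$. Apply \eqref{eq:F3} to the ball of radius two around $x$ in $Y^{(S)}$, with the potential set to zero at depth two, and with a parameter decreasing to $\Theta_S$. This gives
$$a_x+\sum\nolimits_yY_{xy}^2\phi_{xy}\leq\Theta_S^2 .$$
For $y\notin U_x\cup\{x\}$ we have $\beta_{xy}\leq\delta$. With \eqref{eq:Ux}, this yields
$$\sum_yw_{xy}^2\one_{|w_{xy}|\leq\eps}\,\phi_{xy}\leq D_x+\frac{6\delta}{\theta^2-\delta}+\frac{\zeta\theta}2\leq\sigma^2+a_x+\zeta\theta .$$
Adding the two bounds, $\sum_yw_{xy}^2\phi_{xy}\leq\sigma^2+\Theta_S^2+\zeta\theta\leq\sigma^2+\theta^2$. So $\theta$ is admissible.
\end{proof}

\section{Lower bound for largest eigenvalues}

For a deterministic set $Q\subset[n]$ of size $o(n)$, let $N=N(Q)$ be the set of $y\notin Q$ such that $|w_{yz}|\leq\eps$ for all $z$. W.h.p.\ $|N|=n-o(n)$. Given $N$, the entries with an index in $N$ are i.i.d.\ with the law of $w$ given $|w|\leq\eps$. They are independent of the other entries, and $W_{QQ}$ keeps its original law. For $x\notin N$ put $v_x:=(w_{xy})_{y\in N}$.

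\begin{lemma}\label{l:witness}
W.h.p.\ one can select disjoint subtrees $T_1,\dots,T_k$ of $Y$, a potential $a'$ on their union $T$, and a set $N=N(Q)$ disjoint from $T$, such that:
\begin{itemize}
\item[(i)] each $T_j$ has depth at most two from some root, $a'=0$ at depth two, and $\|T_j\|_{a'}\geq\max(\vartheta,\tau_k)-\zeta$;
\item[(ii)] the entries of $W_{TT}$ off the edges of the $T_j$ are $o(1)$;
\item[(iii)] $\sigma^2+a_x'-3\delta\leq\|v_x\|_2^2\leq6$ for $x\in T$;
\item[(iv)] for $x,x'\in T$ and each fixed $l\geq0$,
$$\ip{v_x}{W_{NN}^lv_{x'}}=\one_{x=x'}\|v_x\|_2^2\int z^l\,d\nu_\sigma(z)+o(1).$$
\end{itemize}
\end{lemma}
\begin{proof}
We give two constructions. The first is used if $\tau_k>\vartheta$, and the second otherwise. The second is analyzed without conditioning on this event.

{\it Rare trees.} Take $Q=\emptyset$, and condition on the positions and values of all entries exceeding $\eps$ in absolute value. Let $T_1,\dots,T_k$ be the components of $Y$ of largest norm, and let $a':=0$. If $\tau_k>\vartheta$, Proposition~\ref{p:stars}(i) gives (i). The remaining entries are i.i.d., and $|T|\leq kr$. So (ii) and (iii) follow from \eqref{eq:mom} and Chebyshev's inequality.

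{\it Frequent stars.} Fix a frequent pattern $(t_i,a_i')$ with $l\leq r$ leaves and norm at least $\vartheta-\zeta$, and put $\psi_i:=\psi(a_i'-2\delta)$. Let $Q$ be the union of disjoint blocks $Q_{j,i}$ of size $\lceil n/\log n\rceil$, where $1\leq j\leq k$ and $0\leq i\leq l$. Condition on $N$. Call $x\in Q_{j,i}$ good if $\|v_x\|_2^2\geq\sigma^2+a_i'-3\delta$.

These events are independent, and each has probability at least $\psi_i/2$. Indeed, the squared coordinates of $v_x$ stochastically dominate $w^2\one_{|w|\leq\eps}$. By exchangeability and Markov's inequality, given the value of a sum of $n$ i.i.d.\ non-negative terms, $n-|N|$ prescribed terms carry at most a fraction $2(1-|N|/n)=o(1)$ of it with probability at least $1/2$.

Since $\psi_i\geq n^{-1+\eta}$, w.h.p.\ each $Q_{j,i}$ contains $m_{j,i}\geq n\psi_i/(4\log n)$ good vertices. Condition on the good vertices. A good $x\in Q_{j,0}$ is the center of a copy of the pattern if, for each $i\geq1$, some good $y\in Q_{j,i}$ has $|w_{xy}|\geq t_i$. For different $x$ these events are independent, of probability at least $\prod_{i\geq1}m_{j,i}\pi(t_i)/(2n)$. The expected number of centers is at least $n^\eta(8\log n)^{-l-1}$, which tends to infinity. So w.h.p.\ there is a copy for each $j$. Let $T_j$ be the first one. Then (i) and (iii) hold. The entries in (ii) have not been examined, so (ii) holds too.

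It remains to check (iv). In both constructions, given the selection, the vectors $v_x$, $x\in T$, are independent, have exchangeable coordinates, and are independent of $W_{NN}$. Let $x\neq x'$, and condition on the multisets of coordinates. Then $\ip{v_x}{v_{x'}}$ has mean $\ip{v_x}{\one}\ip{v_{x'}}{\one}/|N|$ and variance at most $36/(|N|-1)$. By Bernstein's inequality, w.h.p.\ $|\ip{v_x}{\one}|\leq n^{1/5}$ for all $x\notin N$. Hence $\ip{v_x}{v_{x'}}=o(1)$, and Lemma~\ref{l:iso} gives (iv).
\end{proof}

\begin{prop}\label{p:lower}
W.h.p., $\lambda_k(W)\geq\Lambda(\Theta)-3\zeta$ and $\theta_{n,k}\geq\Theta-3\zeta$.
\end{prop}
\begin{proof}
By Lemma~\ref{l:iso}, the spectral measure of $W_{NN}$ at each coordinate vector is close to $\nu_\sigma$ in probability. Hence so is their average, and $\lambda_k(W)\geq2\sigma-o(1)$ by interlacing. Also $\theta_{n,k}\geq\sigma$. This settles the case $\Theta\leq\sigma+2\zeta$. Otherwise put $\theta:=\Theta-\zeta\geq\sigma+\zeta$ and $\lambda:=\Lambda(\theta)$. The trees of Lemma~\ref{l:witness} satisfy $\|T_j\|_{a'}\geq\theta$.

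{\it The eigenvalue.} By \eqref{eq:F2} and property (ii), there is a $k$-dimensional space of vectors $f$, supported on $T$, with
$$\ip{f}{(W_{TT}+\theta^{-1}\diag(a'))f}\geq(\theta-o(1))\|f\|_2^2 .$$
Let $P(z):=\sum_{l=0}^Rz^l/\lambda^{l+1}$, so that
$$\widetilde P(z):=2P(z)-(\lambda-z)P(z)^2=\sum_{l=0}^{2R+1}z^l/\lambda^{l+1}.$$
We have $\lambda\geq\zeta$, and $2\sigma/\lambda$ is bounded away from one in terms of $\zeta$. So we can choose $R=R(\zeta)$ with $\int\widetilde P\,d\nu_\sigma\geq1/\theta-\zeta/10$. Put $v:=\sum_xf_xv_x$, and extend $f$ to the vector $\widetilde f$ which equals $P(W_{NN})v$ on $N$. By (iii) and (iv),
\begin{align*}
\ip{\widetilde f}{(W-\lambda)\widetilde f}&=\ip{f}{(W_{TT}-\lambda)f}+\ip{v}{\widetilde P(W_{NN})v}\\
&\geq\ip{f}{(W_{TT}-\lambda)f}+\theta^{-1}\sum\nolimits_xf_x^2(\sigma^2+a_x'-3\delta)-0.7\zeta\|f\|_2^2\\
&\geq-\zeta\|f\|_2^2\geq-\zeta\|\widetilde f\|_2^2 .
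\end{align*}
The map $f\mapsto\widetilde f$ is linear and injective. Hence $\lambda_k(W)\geq\lambda-\zeta\geq\Lambda(\Theta)-2\zeta$.

{\it The formula.} A set $S$ with $|S|<k$ misses some $T_j$. Let $x$ be the root of $T_j$, and define $\beta_y$ for its children as in \eqref{eq:F3}, with the potential $a'$. Deleting $S$ lowers each $\|v_y\|_2^2$ by at most $k\eps^2\leq\delta$. So $\beta_{xy}(W^{(S)})\geq\beta_y-4\delta$. Let $\theta_1\geq\zeta$ be admissible for $W^{(S)}$, and put $\theta_2^2:=\theta_1^2+4\delta$. Then $\theta_2^2>\beta_y$, and \eqref{eq:adm} for row $x$ implies
$$a_x'+\sum_{y\ \text{child of}\ x}\frac{(\theta_1/\theta_2)^2\,w_{xy}^2}{1-\beta_y/\theta_2^2}\leq\theta_2^2 .$$
By \eqref{eq:F3}, the tree $T_j$ has norm at most $\theta_2$ once the edges at its root are multiplied by $\theta_1/\theta_2$. Hence
$$\theta\leq\|T_j\|_{a'}\leq\theta_2^2/\theta_1\leq\theta_1+\zeta .$$
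Thus $\theta(W^{(S)})\geq\theta-2\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
By interlacing, $\lambda_k(W)\leq\lambda_1(W^{(S)})$ whenever $|S|<k$. Take $S$ from Proposition~\ref{p:stars}. Propositions~\ref{p:upper}, \ref{p:upper2} and~\ref{p:lower} then show that under \eqref{eq:H}, w.h.p.,
\begin{equation}\label{eq:main}
|\lambda_k(W)-\Lambda(\Theta)|\leq10\zeta(1+\Theta),\qquad|\theta_{n,k}-\Theta|\leq3\zeta .
\end{equation}
Since $\zeta$ is arbitrary, $\lambda_k(W)=\rho_{n,k}+o(1)(1+\rho_{n,k})$.

We may treat the indices with $L_n>0$ and those with $L_n=0$ separately. If $L_n>0$, rescale so that $L_n=1$. Then \eqref{eq:H} holds, and it remains to bound $\rho_{n,k}$ from below. By minimality of $L_n$, $\Prob\{\|\Row_1(W)\|_2\geq1\}\geq n^{-1/2}$. So the sum of $\lfloor n/2k\rfloor$ squared entries is at least $1/(3k)$ with probability at least $n^{-1/2}/(3k)$. Take $2k$ disjoint sets $B_1,\dots,B_{2k}$ of this size. W.h.p.\ each block $W_{B_{2j-1}B_{2j}}$ has a row of squared norm at least $1/(3k)$. A set with $|S|<k$ misses one of these blocks, and $\Lambda(\theta(M))\geq\max_i\|\Row_i(M)\|_2$ by \eqref{eq:adm}. Hence $\rho_{n,k}\geq(3k)^{-1/2}$ w.h.p.

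If $L_n=0$, then $\sigma=0$ and $n\Prob\{w\neq0\}\leq2n^{-1/2}$. W.h.p.\ $W$ has zero diagonal and is a disjoint union of stars with at most two edges. In that case $\lambda_k(W)$ and $\rho_{n,k}$ both equal the $k$-th largest norm of a component.

Replacing $W$ by $-W$ does not change $\rho_{n,k}$. This gives the statement on $\lambda_{n+1-k}$, and hence the one on the norm.
\end{proof}

\begin{Remark}\label{r:TY}
Suppose that $\max|w_{ij}|=o(L_n)$, as is the case when $\xi$ is bounded and $np_n\to\infty$. Then $Y=0$ w.h.p., so $\Theta$ does not depend on $k$, and $\Theta_\emptyset=\theta_n^{\rm row}$. By \eqref{eq:main} and Proposition~\ref{p:upper2}, $\rho_{n,k}/\rho_n^{\rm row}\to1$ for every $k$.
\end{Remark}

\begin{Remark}\label{r:seg}
Let $m:=\max(\sigma,\max_i\|\Row_i(W)\|_2)$, and choose $\theta\geq m$ with $\Lambda(\theta)=2m$. Then $\theta^2-\beta_{ij}\geq2m\theta-m^2\geq m\theta$. So the left side of \eqref{eq:adm} is at most $m\theta\leq\theta^2+\sigma^2$, and $\rho_n\leq2m$. By Lemma~\ref{l:tails}(b), $\|\Row_1(W)\|_2\geq\sigma-o(L_n)$, and w.h.p.\ some row has norm at least $L_n/2$, as shown above. This proves \eqref{eq:seg}.
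\end{Remark}

\section{Non-centered matrices}

\begin{lemma}\label{l:center}
For any sequence of laws there are numbers $c_n$ such that $W_n-c_n\one\one^\top$ is essentially centered.
\end{lemma}
\begin{proof}
After a shift we may assume that $0$ is a median of $w$. If $L_n=0$, no further shift is needed. Otherwise rescale so that $L_n=1$, and put
$$c:=\E[w\one_{|w|\leq1}],\qquad\varsigma^2:=n\E[w^2\one_{|w|\leq1}]\leq4 .$$
Each of the events $\{w>0\}$ and $\{w<0\}$ has probability at most $1/2$. So $\sqrt n|c|\leq\varsigma/\sqrt2$ by the Cauchy--Schwarz inequality, and subtracting $c$ changes the norm of a row by at most $\varsigma/\sqrt2$. By Lemma~\ref{l:tails}(b), $\|\Row_1(W)\|_2\geq\varsigma-o(1)$. Hence the scale $L'$ of $w-c$ satisfies
$$1/4\leq\max(1,\varsigma-o(1))-\varsigma/\sqrt2\leq L'\leq3 .$$
The events $\{|w-c|\leq L'\}$ and $\{|w|\leq1\}$ therefore differ only where $1/5<|w|\leq4$, which has probability $o(1/n)$. Finally, $\E[(w-c)\one_{|w|\leq1}]=c\,\Prob\{|w|>1\}=o(1/n)$.
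\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $M:=W_n-c_n\one\one^\top$, $\mathbf e:=\one/\sqrt n$ and $\mu:=nc_n$, so that $W_n=M+\mu\,\mathbf e\mathbf e^\top$. By symmetry we may assume $\mu\geq0$. The case $M=0$ is trivial. By Theorem~A, $\lambda_1(M)$ and $-\lambda_n(M)$ are $(1+o(1))\rho_n$. We claim that, for fixed $l\geq1$,
\begin{equation}\label{eq:flat}
\ip{\mathbf e}{M^l\mathbf e}=\int z^l\,d\nu_\sigma(z)+o(\rho_n^l).
\end{equation}
If $L_n=0$, then $M$ has $o(n)$ non-zero rows and the claim is clear. Otherwise normalize $L_n=1$, so that $\rho_n\geq1/2$ w.h.p. Let $N=N(\emptyset)$ be defined from $M$, and put $A:=M_{NN}$ and $\mathbf e':=\one_N/\sqrt{|N|}$. Then $\|\mathbf e-\mathbf e'\|_2=o(1)$. Given $N$, the block $M_{N^cN}$ is independent of $A$. By \eqref{eq:mom}, for a fixed vector $v$,
$$\E\big[\|M_{N^cN}v\|_2^2\mid N\big]\leq5|N^c|\,\|v\|_2^2/n=o(1)\|v\|_2^2 .$$
Applying this to $v=A^j\mathbf e'$, $j<l$, we get $\|M^l\mathbf e'-A^l\mathbf e'\|_2=o(\rho_n^l)$. Now \eqref{eq:flat} follows from Lemma~\ref{l:iso}.

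Fix $\zeta>0$. By \eqref{eq:flat} and the Neumann series, uniformly in $\lambda\geq(1+\zeta)\rho_n$,
$$\ip{\mathbf e}{(\lambda-M)^{-1}\mathbf e}=(1+o(1))/\Lambda^{-1}(\lambda).$$
For such $\lambda$, we have $\lambda_1(W_n)\geq\lambda$ if and only if the left side is at least $1/\mu$. Also $\lambda_1(W_n)\geq\lambda_1(M)$, and $\Lambda(cz)\leq c\Lambda(z)$ for $c\geq1$. As $\zeta$ is arbitrary, it follows that
$$\lambda_1(W_n)=(1+o(1))\,\Lambda(\max(\theta_n,\mu)).$$
By interlacing, all other eigenvalues of $W_n$ lie in $[-\|M\|,\|M\|]$. It remains to show that $\lambda_n(W_n)\leq-(1-o(1))\rho_n$.

If $\rho_n\leq2\sigma(1+\zeta)$, then Theorem~A with $k=2$ gives
$$\lambda_n(W_n)\leq\lambda_{n-1}(M)\leq-(1-o(1))\rho_n/(1+\zeta).$$
Otherwise let $f$ be a unit eigenvector of $M$ for $\lambda_n(M)$. By \eqref{eq:flat}, for every $l$,
$$\ip{f}{\mathbf e}^2\leq\ip{\mathbf e}{M^{2l}\mathbf e}/\lambda_n(M)^{2l}\leq(1+\zeta)^{-2l}+o(1).$$
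So $\ip{f}{\mathbf e}=o(1)$. The quadratic forms of $W_n$ and $M$ agree on $\mathbf e^\perp$, and the projection of $f$ onto $\mathbf e^\perp$ is the required test vector.
\end{proof}

\section{Outliers in the spectrum of sparse subgaussian matrices}

\begin{proof}[Proof of Corollary~C]
The function $J$ is finite and convex, vanishes at $0$, and is positive on $(0,\infty)$. The function $I$ is continuous and satisfies
$$\min\big(J(u/2),\kappa u/4\big)\leq I(u)\leq\min\big(J(u),\kappa u\big).$$
Scaling $a$, $a'$ and $u$ together gives $I(cu)\leq cI(u)$ for $0<c\leq1$. So both functions increase strictly from $0$ to $\infty$, and the inverses are well defined.

Let $d:=np_n$. By Chernoff's inequality, $W_n/(A\sqrt d)$ satisfies \eqref{eq:H} for a large constant $A$. We measure weights in units of $\sqrt d$, so that $\sigma=1$. This only rescales $\eps,\zeta,\delta$ by constants. For $t>\eps$ and $z\geq0$ we have
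\begin{equation}\label{eq:ld}
\pi(t)=e^{-(\kappa+o(1))t^2d},\qquad\psi(z)\leq e^{-J(z)d},\qquad\psi(z-\delta)\geq e^{-(J(z)+o(1))d}.
\end{equation}
The first relation is the hypothesis on $\xi$. It is uniform in $t$, and for $\kappa=\infty$ it means that $\pi(t)$ is smaller than any power of $1/n$. The second is Chernoff's bound. The third is Cram\'er's lower bound \cite[Chapter~2]{DZ}: apply the G\"artner--Ellis theorem with $\xi\one_{|\xi|\leq K}$ in place of $\xi$, and let $K\to\infty$.

The bounds on $\psi$ hold equally for sums of $n-o(n)$ untruncated terms. A union bound, together with the independence of the rows of $W_{QQ^c}$ for $|Q|=\lceil n/\log n\rceil$, gives the limit of the largest row norm.

Define the cost of a star with weights $t_i$ and potential $a_i'$ to be $\kappa\sum t_i^2+\sum J(a_i')$. We claim that $I(u)$ is the least cost of a star of norm $\sqrt u$. If some $a_i'\geq u$, the cost is at least $J(u)\geq I(u)$. Otherwise let $a'':=\max_{i\geq1}a_i'$. By \eqref{eq:F3},
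$$u-a_0'=\sum_i\frac{t_i^2\,u}{u-a_i'}\leq\frac u{u-a''}\sum_it_i^2 ,$$
so the cost is again at least $I(u)$. The value $I(u)$ is attained by a single edge or a single vertex.

Put $u_*:=I^{-1}(1/\alpha)$. By \eqref{eq:ld}, lowering the potential of a frequent pattern by $2\delta$ gives a star of cost at most $1/\alpha+o(1)$. Hence $\vartheta\leq\sqrt{u_*}+\sqrt{2\delta}+o(1)$ by \eqref{eq:F1}. Conversely, for $u<u_*$ the optimal star is frequent when $\eps$ is small. By Lemma~\ref{l:first}, w.h.p.\ $I(\tau_1^2)\leq(1+2\eta)/\alpha$; for $\kappa=\infty$ simply $\tau_1=0$. Now \eqref{eq:main} gives the limits of the eigenvalues.

For the three special cases let $\kappa<\infty$, and put
$$h(a):=\kappa a-J(a)=\inf_{0\leq s\leq\kappa}\big\{(\kappa-s)a+\E e^{s\xi^2}-1-s\big\}.$$
This function is non-decreasing and positive for $a>0$. We have
\begin{equation}\label{eq:IJ}
J(u)-I(u)=\max_{0\leq a,a'\leq u}\big\{h(a)+h(a')-h(u)-\kappa aa'/u\big\}.
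\end{equation}

{\it Gaussian entries.} Here $\kappa=1/2$ and $\E e^{s\xi^2}=(1-2s)^{-1/2}$, which gives $h(a)=\frac32((1+a)^{1/3}-1)$. Write $a=3xq(x)$ with $q(x):=1+x+x^2/3$, so that $h(a)=3x/2$. Let $x'$ and $y$ correspond to $a'$ and $u$ in the same way. To see that \eqref{eq:IJ} vanishes, we need
$$x+x'-y\leq\frac{xx'}{y}\cdot\frac{q(x)q(x')}{q(y)}\qquad(0\leq x,x'\leq y).$$
This is trivial if $y\geq x+x'$. Otherwise $q(y)\leq q(x+x')\leq q(x)q(x')$, and $x+x'-y\leq xx'/y$ because $(y-x)(y-x')\geq0$. So $I=J$, and $J(1)=2-3\cdot2^{-2/3}$.

For general $p_n$ we pass to subsequences. If $d/\log n\to\infty$, the entries are $O(\sqrt{\log n})=o(\sqrt d)$ and Remark~\ref{r:TY} applies. If $d/\log n\to0$, measure weights in units of $\sqrt{\log n}$. Then $\sigma\to0$, $\pi(t)=n^{-t^2/2+o(1)}$ and $\psi(z)\leq n^{-z/2+o(1)}$. The squared norm of a star is at most $\sum t_i^2+\sum a_i'$. As above, \eqref{eq:main} gives $\lambda_k(W_n)\sim\sqrt{2\log n}\sim\max|w_{ij}|$ and $\rho_n\sim\sqrt{2\log n}$. It remains to note that $\max|w_{ij}|\leq\rho_n^{\rm row}\leq\rho_n$.

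{\it Failure of the row formula.} If $\E e^{\kappa\xi^2}<\infty$, then $h$ is bounded. With $a=a'=u^{1/3}$, the expression in \eqref{eq:IJ} tends to $\sup h>0$ as $u\to\infty$. So $I^{-1}(1/\alpha)>J^{-1}(1/\alpha)>1$ for all small $\alpha$.

{\it Outliers without heavy rows.} Let $m:=\E\xi^4e^{\kappa\xi^2}\geq1$ and $a_*:=\E\xi^2e^{\kappa\xi^2}-1$. Then $a_*\leq\kappa m<1$. For $a\geq a_*$ the infimum defining $h$ is attained at $s=\kappa$, so
$$h(a_*)=h(1)=\E e^{\kappa\xi^2}-1-\kappa\geq\kappa^2/2 .$$
Taking $a=a'=a_*$ in \eqref{eq:IJ} gives $J(1)-I(1)\geq\kappa^2/2-\kappa^3m^2>0$. For $1/J(1)<\alpha<1/I(1)$ we then have $J^{-1}(1/\alpha)<1<I^{-1}(1/\alpha)$, as required.
\end{proof}

\end{document}
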